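\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\F{\mathbb{F}}
\def\C{\mathbb{C}}
\def\e{\epsilon}
\def\X{\mathbf{X}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\KL}{KL}

\begin{document}

\title[Quantitative structure of large spectra]{Quantitative structure of large spectra\\ in finite abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every set $A\subseteq\F_2^n$ of density $\alpha$ there is a random subspace of codimension $O_\e(\log(2/\alpha))$ which annihilates each character $\gamma$ with probability at least $|\widehat{\mu_A}(\gamma)|^{2+\e}$. The codimension is optimal up to a constant, and the exponent is optimal up to $\e$. This gives a positive definite form of the polynomial Bogolyubov conjecture, and an inverse theorem for additive energy that is valid at all scales and for sets of very different sizes. In general finite abelian groups we obtain corresponding results with a polylogarithmic loss, where the lemmas of Chang and Bloom lose a polynomial.
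\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Terry and Wolf \cite{TW} proved that a stable subset of a finite abelian group is close to a union of cosets, with bounds far better than those in Green's regularity lemma \cite{Green}. Conant \cite{Conant} later made the index polynomial. The analytic core of \cite{TW}, as of much other work built on the method of Croot and Sisask \cite{CS}, converts a dense but unstructured set of almost-periods into a Bohr set. This conversion is cheap for stable sets, which are nearly invariant under many translations. It becomes expensive when the correlations involved are weak. Here we ask what it must cost for arbitrary sets.

Throughout, $G$ is a finite abelian group and $\mu_A:=1_A|G|/|A|$ for non-empty $A\subseteq G$.

\begin{definition}[Spectrum and dimension]
For $\eta\in(0,1]$, put $\Spec_\eta(A):=\{\gamma\in\widehat G:|\widehat{\mu_A}(\gamma)|\geq\eta\}$. A subset of an abelian group has \emph{dimension at most $d$} if there is a set $\Lambda$ of size at most $d$ such that each of its elements is a sum of elements of $\Lambda$ with coefficients in $\{-1,0,1\}$.
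\end{definition}

The standard tools for the conversion are due to Chang \cite{Chang} (see also \cite[Lemma 4.36]{TV}) and to Bloom \cite{Bloom}, who built on work of Bateman and Katz \cite{BK}.

\begin{theorem}[Chang; Bloom]\label{thm:chang}
Let $A\subseteq G$ have density $\alpha$, and let $\eta\in(0,1]$.
\begin{enumerate}[(i)]
\item The set $\Spec_\eta(A)$ has dimension $O(\eta^{-2}\log(2/\alpha))$.
\item Every $\Delta\subseteq\Spec_\eta(A)$ has a subset of size $\Omega(\eta|\Delta|)$ and dimension $O(\eta^{-1}\log(2/\alpha))$.
\end{enumerate}
\end{theorem}

Our main result shows that in $\F_2^n$ the dependence of the dimension on $\eta$ can be removed altogether, at the price of only slightly more than one further factor of $\eta$ in the size.

\begin{theorem}[Main result]\label{thm:main}
For every $\e\in(0,1]$ there is $C=C(\e)$ such that the following holds. Suppose that $A\subseteq\F_2^n$ has density $\alpha>0$. Then there is a random subspace $V\leq\F_2^n$, always of codimension at most $C\log(2/\alpha)$, such that for every character $\gamma$,
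\[\P(\gamma\in V^\perp)\geq|\widehat{\mu_A}(\gamma)|^{2+\e}.\]
\end{theorem}

Taking $A$ to be a subspace shows that the codimension cannot be improved beyond a constant. The exponent cannot be less than $2$: the zero set of a non-degenerate quadratic form in an even number of variables has density about $1/2$, and all its non-trivial Fourier coefficients have size about $2^{-n/2}$.

The polynomial Bogolyubov conjecture predicts that, for some fixed $k$, the sumset $kA$ contains a coset of codimension $O(\log(2/\alpha))$. Sanders \cite{Sanders} obtained codimension $O(\log^4(2/\alpha))$. The exponent was recently lowered to $3$ for $k=4$ by Fei \cite{Fei} and by Hosseini, Kelley and Lovett \cite{HKL}, and to $2$ for larger $k$ in \cite{HKL} and by Polcyn, Reiher and Schoen \cite{PRS}. It is also shown in \cite{HKL} that no fixed convolution power of $\mu_A$ need be almost invariant under a subspace of the conjectured codimension. Theorem \ref{thm:main} is a one-sided comparison, so this barrier does not apply to it. Call a function \emph{positive definite} if it is a non-negative combination of characters.

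\begin{corollary}[Positive definite polynomial Bogolyubov theorem]\label{cor:bog}
Let $A\subseteq\F_2^n$ have density $\alpha>0$, and let $\e,\eta\in(0,1]$.
\begin{enumerate}[(i)]
\item For every positive definite $\phi$ there is a subspace $V$ of codimension $O(\log(2/\alpha))$ such that $\E_{v\in V}\phi(v)\geq\E_{a,b,c\in A}\phi(a+b+c)$.
\item If $f:\F_2^n\to\C$ satisfies $\|f*\mu_A\|_2^2\geq\eta\|f\|_2^2$, then there is a subspace $V$ of codimension $O_\e(\log(2/\alpha))$ such that $\|f*\mu_V\|_2^2\geq\eta^{1+\e}\|f\|_2^2$.
\end{enumerate}
\end{corollary}

The conjecture with $k=3$ is statement (i) for $\phi=1_{3A}$, with a coset in place of $V$. That function need not be positive definite, and we do not prove the conjecture itself. Part (ii) is the conversion of almost-periods with which we began. For $f=1_S$ it implies that $S$ has density at least $\eta^{1+\e}$ on a coset of $V$.

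In a general finite abelian group we lose a power of $\log(2/\eta)$. This is still an exponential improvement on the dependence on $\eta$ of the dimension in Theorem \ref{thm:chang}.

\begin{theorem}[Main result: general groups]\label{thm:general}
There is an absolute constant $c$, and for every $\e\in(0,1]$ there is $C=C(\e)$, such that the following holds. Suppose that $A\subseteq G$ has density $\alpha>0$, and that $\sigma$ is a probability measure on $\Spec_\eta(A)$. Then there is $\Delta\subseteq\widehat G$ of dimension at most $C\log(2/\alpha)\log^c(2/\eta)$ with $\sigma(\Delta)\geq C^{-1}\eta^{2+\e}$. If $G=\F_2^n$, the factor $\log^c(2/\eta)$ may be omitted.
\end{theorem}

The same argument yields an inverse theorem for the additive energy $E(A,B)$, the number of solutions to $a+b=a'+b'$ with $a,a'\in A$ and $b,b'\in B$.

\begin{corollary}[Inverse theorem for additive energy]\label{cor:energy}
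There is an absolute constant $c$, and for every $\e\in(0,1]$ there is $C=C(\e)$, such that the following holds. Suppose that $A,B\subseteq G$ are non-empty and $E(A,B)\geq|A||B|^2/K$. Then $B$ has a subset of size at least $C^{-1}K^{-1-\e}|B|$ and dimension at most $C\log(2|A|)\log^c(2K)$. If $G=\F_2^n$, the factor $\log^c(2K)$ may be omitted.
\end{corollary}

In particular, \emph{if $B\subseteq\F_2^n$ and $E(B,B)\geq|B|^{2+\theta}$, then some subspace of size $(2|B|)^{O_\e(1)}$ contains $\Omega_\e(|B|^{\theta-\e})$ elements of $B$}. The exponent $\theta$ is best possible, as a union of independent cosets of a subspace of size $|B|^\theta$ shows. The Balog--Szemer\'edi--Gowers theorem, combined with the theorem of Gowers, Green, Manners and Tao \cite{GGMT}, gives a smaller subspace, but only when $\theta$ is close to $1$. As we recall it, work of Cohen \cite{Cohen} reaches a conclusion like ours under the stronger hypothesis $|B+B|\leq|B|^{2-\theta}$. For unequal sets, Shkredov and Yekhanin \cite{SY} found a subset of $B$ of size $\Omega(K^{-1/2}|B|)$ and dimension $O(K\log(2|A|))$.

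Section \ref{sec:background} introduces the notion of a biased measure on $\widehat G$ and collects the results we quote. Section \ref{sec:pin} contains the main new step, in which we amplify the bias of a measure by conditioning its random walk on the endpoint. The principle that conditioning makes exchangeable variables nearly independent is familiar from \cite{Mon,RT}, and entropy increments of a random walk on $\widehat G$ also appear in \cite{PRS}. Each amplification costs a constant factor in the dimension. In Section \ref{sec:smooth} we show how to win this factor back in $\F_2^n$. That section is largely an adaptation of known ideas. It uses the fibring identity and endgame of \cite{GGMT}, sifting as in Kelley and Meka \cite{KM}, and a dual form of an induction that we remember from \cite{Cohen}. No statement from \cite{Cohen} is assumed. The two steps are iterated in Section \ref{sec:boot}, and the results above are deduced in Section \ref{sec:struc}.

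\section{Analytic background}\label{sec:background}

All logarithms are natural, and we write $\widehat G$ additively. Norms and convolutions on $G$ refer to the uniform probability measure, and $\widehat f(\gamma):=\E_xf(x)\gamma(x)$. For a probability measure $\sigma$ on $\widehat G$ we put $\widehat\sigma(x):=\sum_\gamma\sigma(\gamma)\gamma(x)$, and write $\sigma^{*p}$ for the law of the sum of $p$ independent samples from $\sigma$. By orthogonality,
\begin{equation}\label{eq:fourier}
\sum_y\sigma^{*p}(y)^2=\E_x|\widehat\sigma(x)|^{2p}\quad\text{and}\quad\max_y\sigma^{*p}(y)\leq\E_x|\widehat\sigma(x)|^p.
\end{equation}
Let $m(\sigma,d)$ be the largest $\sigma$-measure of a set of dimension at most $d$. Over $\F_2$ this is the largest measure of a subspace of dimension at most $d$.

\begin{definition}[Biased measure]
A probability measure $\sigma$ on $\widehat G$ is \emph{$(h,s)$-biased} if the set $\{x\in G:|\widehat\sigma(x)|\geq e^{-s}\}$ has density at least $e^{-h}$.
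\end{definition}

This property is preserved when $h$ or $s$ is increased. When $s$ is bounded, Chang's lemma tells us all we need.

\begin{lemma}[Strongly biased measures]\label{lem:base}
If $\sigma$ is $(h,s)$-biased, with $h\geq1$ and $s\geq0$, then $m(\sigma,d)\geq e^{-s}/4$ for some $d\ll e^{2s}h$.
\end{lemma}

\begin{proof}
There is a set $A$ of density at least $e^{-h}/3$ on which $|\widehat\sigma|\geq e^{-s}$ and the argument of $\widehat\sigma$ lies in an arc of length $2\pi/3$. Hence $\sum_\gamma\sigma(\gamma)|\widehat{\mu_A}(\gamma)|\geq|\E_{x\in A}\widehat\sigma(x)|\geq e^{-s}/2$. It follows that $\Spec_{e^{-s}/4}(A)$ has measure at least $e^{-s}/4$, and Theorem \ref{thm:chang}(i) applies.
\end{proof}

We write $H$, $I$ and $\KL$ for entropy, mutual information and relative entropy. For independent $G$-valued random variables we have the standard submodularity inequality
\begin{equation}\label{eq:KV}
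H(X+Y+Z)-H(X+Y)\leq H(Y+Z)-H(Y).
\end{equation}
For random variables in $\F_2^n$, the Ruzsa distance is $d[X;Y]:=H(X'+Y')-H(X)/2-H(Y)/2$, where $X'$ and $Y'$ are independent copies of $X$ and $Y$. Let $U_V$ denote a uniformly random element of $V$. We quote the entropic form of Marton's conjecture \cite[Theorem 1.8]{GGMT} and the entropic Balog--Szemer\'edi--Gowers lemma \cite[Lemma A.2]{GGMT}.

\begin{theorem}[Gowers--Green--Manners--Tao]\label{thm:pfr}
Let $X$ and $Y$ be random variables in $\F_2^n$.
\begin{enumerate}[(i)]
\item There is a subspace $V$ with $d[X;U_V]\leq6d[X;Y]$.
\item If $X$ and $Y$ are jointly distributed and $Z:=X+Y$, then
\[\sum_z\P(Z=z)\,d[(X|Z=z);(Y|Z=z)]\leq3I(X;Y)+2H(Z)-H(X)-H(Y).\]
\end{enumerate}
\end{theorem}

\section{Conditioning a random walk amplifies bias}\label{sec:pin}

The following proposition holds in every finite abelian group.

\begin{proposition}[Amplification]\label{prop:pin}
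For every $\delta\in(0,1)$ there is $K=K(\delta)\geq2/\delta$ such that the following holds. If $\sigma$ is $(h,s)$-biased and $h\geq s\geq K$, then there is a $(Kh,\delta s)$-biased probability measure $\sigma'$ with $\sigma'\leq e^{(2+\delta)s}\sigma$ pointwise.
\end{proposition}

Before proving it, we record what it gives on iteration.

\begin{proposition}[Biased measures are dense on small spans]\label{prop:crude}
There is an absolute constant $c$ such that if $\sigma$ is $(h,s)$-biased and $h\geq s\geq1$, then $m(\sigma,d)\gg e^{-5s}$ for some $d\ll hs^c$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:crude} assuming Proposition \ref{prop:pin}]
Let $K:=K(1/2)$. Starting from $\sigma_0:=\sigma$, we obtain $(K^jh,2^{-j}s)$-biased measures $\sigma_j$, and we stop at the first $j$ with $2^{-j}s<K$. Then $2^j\leq s$, so $K^j\leq s^{\log_2K}$. Moreover $\sigma_j\leq e^{5s}\sigma$, by summing a geometric series. Now apply Lemma \ref{lem:base} to $\sigma_j$.
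\end{proof}

To prove Proposition \ref{prop:pin}, we shall find a length $p$ and an endpoint $y$ such that the steps of a walk conditioned to reach $y$ at time $p$ are nearly independent. Their common law must then be strongly biased, since nearly independent samples from it have a fixed sum.

\begin{proof}[Proof of Proposition \ref{prop:pin}]
Put $\theta:=\delta^3/2400$, $\tau:=\theta^2$ and $M:=\lceil e^{1/\tau}\rceil$. We take $K$ to be sufficiently large in terms of $\delta$.

\emph{Step 1: choosing a scale.} Let $\Phi(P):=-\log\E_x|\widehat\sigma(x)|^{2P}$. Then $0\leq\Phi(P)\leq h+2sP$, and $\Phi(P)/P$ is non-increasing by the nesting of norms. With $q_0:=\lceil h/(\tau s)\rceil$, we have $\Phi(P)/P\leq(2+\tau)s\leq3s$ for all $P\geq q_0$. By the pigeonhole principle there is $0\leq i\leq3M/\tau$ such that $q:=2^iq_0$ and $P:=Mq$ satisfy
\[\frac{\Phi(P)}{P}-\frac{\Phi(2P)}{2P}\leq\frac{\tau s}{M}.\]
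Note that $sP=O_\delta(h)$, because $h\geq s$. Since $\Phi(2P-q)\geq(2P-q)\Phi(2P)/(2P)$, we obtain
\begin{equation}\label{eq:scale}
2\Phi(P)-\Phi(2P-q)\leq2\Phi(P)-\Phi(2P)+q\,\frac{\Phi(2P)}{2P}\leq(2+3\tau)sq.
\end{equation}

\emph{Step 2: a tilted walk.} Let $(\xi_1,\dots,\xi_P)$ be a random element of $\widehat G^P$ with law
\[e^{\Phi(P)}\sigma(\xi_1)\cdots\sigma(\xi_P)\,\sigma^{*P}(\xi_1+\dots+\xi_P).\]
This is a probability measure by \eqref{eq:fourier}. For $1\leq p\leq P$ put
\[Y_p:=\xi_1+\dots+\xi_p\quad\text{and}\quad\Psi(p):=-\E\log\sigma^{*p}(Y_p)\geq0.\]
The law of $Y_q$ is $\lambda:=\sigma^{*q}\cdot v$, where
\[v(y):=e^{\Phi(P)}\sum_z\sigma^{*(P-q)}(z)\,\sigma^{*P}(y+z).\]
Parseval's identity gives $\sum_yv(y)^2=e^{2\Phi(P)-\Phi(2P-q)}$. Now $\E\log v(Y_q)=\KL(\lambda\|\sigma^{*q})\geq0$, so by Jensen's inequality and \eqref{eq:scale},
\begin{equation}\label{eq:psi}
\Psi(q)=\E\log\frac{v(Y_q)^2}{\lambda(Y_q)}-\E\log v(Y_q)\leq\log\sum_yv(y)^2\leq(2+3\tau)sq.
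\end{equation}

\emph{Step 3: near-independence.} Let $2\leq p\leq P$. The tilt depends on $\xi_1,\dots,\xi_p$ only through their sum. Hence, given $Y_p=y$, their joint law is $\sigma^{\otimes p}$ conditioned on the sum being $y$. Call this law $Q_{p,y}$. Each of its marginals is
\[\sigma_{p,y}(\gamma):=\sigma(\gamma)\,\sigma^{*(p-1)}(y-\gamma)/\sigma^{*p}(y).\]
Define the non-negative quantities $a_p(y):=\KL(\sigma_{p,y}\|\sigma)$ and $t_p(y):=\KL(Q_{p,y}\|\sigma_{p,y}^{\otimes p})/p$. Then
\[-\log\sigma^{*p}(y)=\KL(Q_{p,y}\|\sigma^{\otimes p})=p\,(a_p(y)+t_p(y)),\]
and the formula for $\sigma_{p,y}$ shows that $\E a_p(Y_p)=\Psi(p)-\Psi(p-1)$. Writing $u(p):=\Psi(p)/p$, we deduce that
\[\E a_p(Y_p)+\E t_p(Y_p)=u(p)\quad\text{and}\quad\E t_p(Y_p)=(p-1)\big(u(p-1)-u(p)\big).\]
In particular $u$ is non-increasing, and by \eqref{eq:psi},
\[\sum_{q<p\leq P}\frac{\E t_p(Y_p)}{p-1}\leq u(q)\leq3s.\]
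Since $\sum_{q<p\leq P}1/(p-1)\geq\log M\geq1/\tau$, some $p$ with $q<p\leq P$ has $\E t_p(Y_p)\leq3\tau s$. For this $p$ we also have $\E a_p(Y_p)\leq u(q)\leq(2+3\tau)s$. We may therefore fix $y$ with $a_p(y)+t_p(y)/\theta\leq(2+6\theta)s$. Writing $\rho:=\sigma_{p,y}$ and $Q:=Q_{p,y}$, we have
\begin{equation}\label{eq:pinned}
\KL(\rho\|\sigma)\leq(2+6\theta)s\quad\text{and}\quad\KL(Q\|\rho^{\otimes p})\leq3\theta sp.
\end{equation}

\emph{Step 4: truncation.} Let $\Delta:=\{\gamma:\rho(\gamma)\leq e^{(2+\delta/2)s}\sigma(\gamma)\}$. The negative part of $\log(\rho/\sigma)$ has $\rho$-mean at most $1$. By \eqref{eq:pinned}, its positive part therefore has mean at most $(2+\delta/4)s$, and Markov's inequality gives $\beta:=\rho(\Delta)\geq\delta/10$. Let $\sigma'$ be $\rho$ conditioned on $\Delta$. As $s\geq K$, we have $\sigma'\leq e^{(2+\delta)s}\sigma$.

Given a $p$-tuple of characters, let $J$ be the set of positions whose entries lie in $\Delta$, and condition on $J$ and on the entries outside $J$. Under $\rho^{\otimes p}$ the remaining entries are then independent with law $\sigma'$, while under $Q$ they have a fixed sum. The chain rule for relative entropy and \eqref{eq:pinned} give
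\[\E_Q\Big[-\log\max_z(\sigma')^{*|J|}(z)\Big]\leq3\theta sp.\]
Since $\E_Q|J|=\beta p$, we have $|J|\geq\beta p/2$ with probability at least $\beta/2$. Hence there is an integer $j\geq\beta p/2$ with $\max_z(\sigma')^{*j}(z)\geq e^{-h'}$, where $h':=6\theta sp/\beta$.

By \eqref{eq:fourier} we have $\E_x|\widehat{\sigma'}(x)|^j\geq e^{-h'}$, so $|\widehat{\sigma'}|^j\geq e^{-h'}/2$ on a set of density at least $e^{-h'}/2$. Thus $\sigma'$ is $(h'+1,(h'+1)/j)$-biased. Finally, $h'+1\leq sP+1\leq Kh$, and
\[(h'+1)/j\leq12\theta s/\beta^2+1\leq\delta s/2+1\leq\delta s.\qedhere\]
\end{proof}

\section{Building a subspace in the absence of smoothing}\label{sec:smooth}

In this section all groups are finite vector spaces over $\F_2$. We show that if a set has no significant density increment on any coset, then a single convolution makes it much more uniform.

\begin{proposition}[Sets without increments are smoothing]\label{prop:smooth}
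For every $\e>0$ there is $\kappa>0$ such that the following holds. Suppose that $A\subseteq G$ has density at least $e^{-h}$, and that $\|\mu_A*\mu_V\|_\infty\leq|G/V|^\kappa$ for all $V\leq G$. Then $\|\mu_A*\mu_A\|_2^2\leq32e^{\e h}$.
\end{proposition}

We deduce this from an entropic statement.

\begin{proposition}[Sums are nearly uniform on cosets]\label{prop:entropy}
For every $\e>0$ there is $C$ such that the following holds. Let $X_1,X_2$ be independent copies of a $G$-valued random variable, and put $D:=\log|G|-H(X_1)$. Then there is $V\leq G$, with quotient map $\pi$, such that $\log|G/V|\leq CD$ and
\[\log|V|-H(X_1+X_2\,|\,\pi X_1,\pi X_2)\leq\e D.\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:smooth} assuming Proposition \ref{prop:entropy}]
Put $F:=\mu_A*\mu_A$, $\Lambda:=\|F\|_2^2$ and $S:=\{x:F(x)\geq\Lambda/8\}$. We may assume that $\Lambda\geq8$. The probability density $F^2/\Lambda$ gives mass at most $1/8$ to the complement of $S$. The set $A_t:=A\cap(A+t)$ has density $(|A|/|G|)^2F(t)$, and expanding the square shows that
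\[F^2/\Lambda=\E_t\,(F(t)^2/\Lambda)\,\mu_{A_t}*\mu_{A_t}.\]
By Markov's inequality there is therefore $t\in S$ such that independent uniform elements $X_1,X_2$ of $A_t$ satisfy $\P(X_1+X_2\notin S)\leq1/4$. Since $t\in S$, the set $A_t$ has density at least $e^{-2h}$.

Apply Proposition \ref{prop:entropy} with $\e/24$ in place of $\e$, obtaining $V$ with $\log|G/V|\leq2Ch$. Conditioned on values of $\pi X_1$ and $\pi X_2$, the sum $X_1+X_2$ becomes a random variable $Z$ supported on a coset $z+V$. By Markov's inequality again, these values can be chosen so that
\[\P(Z\in S)\geq1/2\quad\text{and}\quad\log|V|-H(Z)\leq\e h/4.\]
If $S$ has density $\theta$ in $z+V$, then $\log|V|-H(Z)\geq\P(Z\in S)\log(1/\theta)-\log2$. Hence $\theta\geq e^{-\e h/2}/4$, and
\[\frac{\Lambda}{32}\,e^{-\e h/2}\leq F*\mu_V(z)\leq\|\mu_A*\mu_V\|_\infty\leq e^{2C\kappa h}.\]
It remains to take $\kappa:=\e/(4C)$.
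\end{proof}

The proof of Proposition \ref{prop:entropy} is by an induction that requires side information. A \emph{source} on $G$ is a pair $\X=(X,\omega)$ of jointly distributed, finitely valued random variables with $X\in G$. Writing $(X_i,\omega_i)$ for independent copies of $\X$, we set
\[D(\X):=\log|G|-H(X_1|\omega_1),\qquad D_2(\X):=\log|G|-H(X_1+X_2|\omega_1,\omega_2),\]
and $R(\X):=D(\X)-D_2(\X)$. All three are non-negative.

A subspace $V$ with quotient map $\pi$ gives rise to the source $\pi\X:=(\pi X,\omega)$ on $G/V$. It also gives a source $\X_V$ on $V$, obtained by adjoining $\pi X$ to $\omega$ and subtracting from $X$ a fixed representative of its coset. The chain rule yields
\begin{equation}\label{eq:fibring}
D(\X)=D(\pi\X)+D(\X_V),\qquad R(\X)=R(\pi\X)+R(\X_V)+J_V,
\end{equation}
where $J_V:=I(X_1+X_2;\pi X_1\,|\,\pi(X_1+X_2),\omega_1,\omega_2)\geq0$. The second identity is the fibring identity of \cite{GGMT}. For $V'\leq V$, the sources $(\X_V)_{V'}$ and $\X_{V'}$ have the same values of $D$ and $D_2$.

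\begin{lemma}[Slow smoothing is visible in a quotient]\label{lem:capture}
For every $\eta>0$ there is $C$ such that every source $\X$ with $D_2(\X)\geq\eta D(\X)$ admits a subspace $V$ with $\log|G/V|\leq CD(\X)$ and $D(\pi\X)\geq D(\X)/C$.
\end{lemma}

\begin{proof}
The statement is trivial for $\eta\geq2$. We assume it for some $\eta\in(0,2]$, with constant $C$, and deduce it for $\eta-\beta$, where $\beta:=\eta^2/1000$. This suffices, because the resulting sequence of values of $\eta$ tends to $0$.

\emph{Claim.} There is $C_1=C_1(\eta)\geq1$ such that every source with $D_2(\X)\geq(\eta-2\beta)D(\X)$ admits $V$ with $\log|G/V|\leq C_1D(\X)$ and
\[(D+R)(\X_V)\leq(D+R)(\X)-D(\X)/C_1.\]

Abbreviate $D(\X)$ and $D_2(\X)$ to $D$ and $D_2$, and note that $D_2\geq\eta D/2$. By \eqref{eq:fibring} it is enough to find $V$ with $\log|G/V|\ll_\eta D$ and $D(\pi\X)+J_V\gg_\eta D$. Define
\[\X^+:=(X_1+X_2,(\omega_1,\omega_2))\quad\text{and}\quad\X^-:=(X_1,(X_1+X_2,\omega_1,\omega_2)),\]
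so that $D(\X^+)=D_2$ and $D(\X^-)=2D-D_2$.

If $D_2(\X^+)\geq\eta D(\X^+)$, we apply the hypothesis to $\X^+$ and use $D(\pi\X)\geq D(\pi\X^+)$. If $D_2(\X^-)\geq\eta D(\X^-)$, we apply it to $\X^-$ and use
\[D(\pi\X^-)=\log|G/V|-H(\pi X_1|\pi(X_1+X_2),\omega_1,\omega_2)+J_V\leq2D(\pi\X)+J_V.\]
So we may suppose that neither inequality holds. Put
\[T_1:=X_1+X_2,\quad T_2:=X_1+X_3,\quad T_3:=X_2+X_3,\quad S:=X_1+\dots+X_4,\]
and let $\Omega:=(S,\omega_1,\dots,\omega_4)$ and $I_0:=I(T_1;T_2|\Omega)$. Applying \eqref{eq:fibring} to the source $((X_1,X_2),(\omega_1,\omega_2))$ on $G^2$ and the diagonal subspace gives $2R(\X)=R(\X^+)+R(\X^-)+I_0$. Equivalently,
\[D_2(\X^+)+D_2(\X^-)=2D_2+I_0.\]
The left-hand side is at most $2\eta D$, and $D_2(\X^-)\leq\eta(2D-D_2)$. It follows that
\begin{equation}\label{eq:tight}
I_0\leq4\beta D\quad\text{and}\quad D_2(\X^+)\geq\eta D_2-4\beta D\geq(\eta^2/2-4\beta)D.
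\end{equation}

For each value $\theta$ of $(T_3,\Omega)$, let $T_\theta$ have the conditional law of $T_1$, and let $d_\theta$ be the Ruzsa distance between the conditional laws of $T_1$ and $T_2$. We have $T_1+T_2=T_3$, and the three entropies $H(T_i|\Omega)$ are equal by symmetry. Theorem \ref{thm:pfr}(ii) therefore gives $\E d_\theta\leq3I_0$. By Theorem \ref{thm:pfr}(i) there are subspaces $V_\theta$ with $d[T_\theta;U_\theta]\leq6d_\theta$, where $U_\theta$ is an independent uniform element of $V_\theta$. Since $H(T_\theta+U_\theta)$ is at least both $H(T_\theta)$ and $\log|V_\theta|$, we have
\begin{equation}\label{eq:close}
H(T_\theta+U_\theta)-H(T_\theta)\leq12d_\theta\quad\text{and}\quad H(T_\theta)-\log|V_\theta|\leq12d_\theta.
\end{equation}
The variables $T_1,T_3,S,X_1$ determine $X_1,\dots,X_4$, so $\E H(T_\theta)\geq\log|G|-4D$. Thus
\[\E\log|G/V_\theta|\leq4D+36I_0\leq5D.\]
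Next, let $\pi_\theta$ be the quotient map of $V_\theta$, and let $(X_5,\omega_5)$ be a further independent copy of $\X$. By \eqref{eq:KV} and \eqref{eq:close},
\[D(\pi_\theta\X)\geq\log|G|-H(X_5+T_\theta+U_\theta|\omega_5)\geq\log|G|-H(X_5+T_\theta|\omega_5)-12d_\theta.\]
Conditioning reduces entropy, so
\[\E H(X_5+T_\theta|\omega_5)\leq H(X_5+X_1+X_2|\omega_1,\omega_2,\omega_5)\leq H(S|\omega_1,\dots,\omega_4).\]
Together with \eqref{eq:tight}, this gives $\E D(\pi_\theta\X)\geq D_2(\X^+)-36I_0\geq\eta^2D/3$. Hence some $\theta$ satisfies
\[D(\pi_\theta\X)-\frac{\eta^2}{30}\log|G/V_\theta|\geq\frac{\eta^2D}{6}.\]
As $D(\pi_\theta\X)\leq D$, the subspace $V_\theta$ proves the claim.

Now suppose that $D_2\geq(\eta-\beta)D>0$, the case $D=0$ being trivial. If a subspace $V$ has $D(\pi\X)<\beta D$, then \eqref{eq:fibring} gives $D(\X_V)\geq D/2$ and
\[D_2(\X_V)\geq D(\X_V)-R(\X)\geq(\eta-2\beta)D\geq(\eta-2\beta)D(\X_V).\]
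The claim then applies to $\X_V$. It yields $V'\leq V$ with $\log|V/V'|\leq C_1D$, and passing to $V'$ lowers $D+R$ by at least $D/(2C_1)$. This quantity is non-negative, and is at most $2D$ when $V=G$. After at most $4C_1$ steps we therefore reach a subspace with $D(\pi\X)\geq\beta D$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:entropy}]
Regard $X_1$ as a source $\X$ with constant $\omega$, and start with $V=G$. The quantity to be bounded is $D_2(\X_V)$. If it exceeds $\e D$, then $D(\X_V)>\e D$ and $D_2(\X_V)\geq\e D(\X_V)$. Lemma \ref{lem:capture} then gives $V'\leq V$ with $\log|V/V'|\leq CD$ and $D(\X_{V'})\leq D(\X_V)-\e D/C$. This can happen at most $C/\e$ times.
\end{proof}

\section{Bootstrapping the argument}\label{sec:boot}

Proposition \ref{prop:pin} decreases $s$ and increases $h$. In $\F_2^n$, Proposition \ref{prop:smooth} allows us to do the reverse. The important point is that the loss in $s$ does not depend on the gain in $h$.

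\begin{lemma}[Restricting a biased measure]\label{lem:restrict}
Let $G=\F_2^n$ and $\e\in(0,1]$, and let $\sigma$ be $(h,s)$-biased with $h\geq s\geq1$. Then there is $V\leq G$ of codimension $O_\e(h)$ such that the image of $\sigma$ in $\widehat V=\widehat G/V^\perp$ is $(\e h+10s,3s)$-biased.
\end{lemma}

\begin{proof}
There is a set $A$ of density at least $e^{-h-1}$ on which $\widehat\sigma$ has constant sign and $|\widehat\sigma|\geq e^{-s}$. Take $\kappa$ from Proposition \ref{prop:smooth}, and choose a coset $x+V$ that maximises
\[|G/V|^{-\kappa}\,|A\cap(x+V)|/|V|.\]
Then $\log|G/V|\leq(h+1)/\kappa$. By maximality, $A':=(A+x)\cap V$ satisfies the hypotheses of Proposition \ref{prop:smooth} inside $V$, with $h+1$ in place of $h$. Normalising on $V$ and putting $F:=\mu_{A'}*\mu_{A'}$, we obtain $\|F\|_2^2\leq32e^{\e(h+1)}$.

Averaging $\widehat\sigma$ over $x+A'\subseteq A$ gives $\sum_\gamma\sigma(\gamma)|\widehat{\mu_{A'}}(\gamma|_V)|\geq e^{-s}$. By the Cauchy--Schwarz inequality,
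\[\E_{v\in V}F(v)\widehat\sigma(v)=\sum_\gamma\sigma(\gamma)\,\widehat{\mu_{A'}}(\gamma|_V)^2\geq e^{-2s}.\]
Let $\theta$ be the density in $V$ of the set on which $|\widehat\sigma|\geq e^{-2s}/2$. Then $e^{-2s}/2\leq\theta^{1/2}\|F\|_2$, so $\theta\geq e^{-4s-\e(h+1)}/128\geq e^{-\e h-10s}$. The Fourier transform of the image of $\sigma$ is the restriction of $\widehat\sigma$ to $V$, so this proves the lemma.
\end{proof}

We can now prove the statement from which all our results follow.

\begin{theorem}[Efficient concentration of biased measures]\label{thm:conc}
There is an absolute constant $c$ such that the following holds for every $\e\in(0,1]$. If $\sigma$ is $(h,s)$-biased and $h\geq s\geq1$, then $m(\sigma,d)\gg_\e e^{-(2+\e)s}$ for some $d\ll_\e hs^c$. If $G=\F_2^n$, we may take $d\ll_\e h$.
\end{theorem}

\begin{proof}
We first show that when $G=\F_2^n$,
\begin{equation}\label{eq:crude}
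m(\sigma,d)\gg e^{-13s}\quad\text{for some }d\ll h.
\end{equation}
Let $K:=K(1/6)$ be as in Proposition \ref{prop:pin}, and set $s_j:=2^{-j}s$ and $h_j:=2^{-j}(h+40Ks)$. The measure $\sigma_0:=\sigma$ is $(h_0,s_0)$-biased.

Suppose that $\sigma_j$ is $(h_j,s_j)$-biased, on the dual of some subspace of $G$, and that $s_j\geq K$. Apply Lemma \ref{lem:restrict} with parameter $1/(4K)$, and then apply Proposition \ref{prop:pin} with $\delta=1/6$ to the resulting image of $\sigma_j$. We obtain a measure $\sigma_{j+1}$ which is at most $e^{13s_j/2}$ times that image, and which is $(h_j/4+10Ks_j,s_j/2)$-biased. Since $40Ks_j\leq h_j$, it is $(h_{j+1},s_{j+1})$-biased. Taking preimages of subspaces shows that, for all $d$,
\[m(\sigma_j,d+O(h_j))\geq e^{-13s_j/2}\,m(\sigma_{j+1},d).\]
We stop when $s_j<K$ and apply Lemma \ref{lem:base}. As $\sum_js_j\leq2s$ and $\sum_jh_j\ll h$, this gives \eqref{eq:crude}.

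To obtain the sharp exponent, put $\delta:=\e/14$. If $s<K(\delta)$, then Lemma \ref{lem:base} suffices. Otherwise Proposition \ref{prop:pin} gives a $(K(\delta)h,\delta s)$-biased measure $\sigma'\leq e^{(2+\delta)s}\sigma$, and $\delta s\geq1$. We apply Proposition \ref{prop:crude} to $\sigma'$, or \eqref{eq:crude} if $G=\F_2^n$. This gives $d$ of the required size with
\[m(\sigma,d)\geq e^{-(2+\delta)s}m(\sigma',d)\gg e^{-(2+14\delta)s}.\qedhere\]
\end{proof}

\section{Structural consequences}\label{sec:struc}

\begin{proof}[Proof of Theorem \ref{thm:general}]
By Parseval's identity, $|\Spec_\eta(A)|\leq\alpha^{-1}\eta^{-2}$. If $\eta^\e\leq\alpha$, then some single character has measure at least $\eta^{2+\e}$ and we are done. So we may assume that $\log(1/\eta)\leq\e^{-1}\log(1/\alpha)$.

There is a set of characters of measure at least $1/3$ on which the argument of $\widehat{\mu_A}$ lies in an arc of length $2\pi/3$. Let $\sigma_1\leq3\sigma$ be $\sigma$ conditioned on this set. Then
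\[|\E_{x\in A}\widehat{\sigma_1}(x)|=\Big|\sum_\gamma\sigma_1(\gamma)\widehat{\mu_A}(\gamma)\Big|\geq\eta/2,\]
so $|\widehat{\sigma_1}|\geq\eta/4$ on a proportion at least $\eta/4$ of $A$. Thus $\sigma_1$ is $(h,s)$-biased with $s:=\log(4/\eta)$ and $h:=s+\log(1/\alpha)\ll_\e\log(2/\alpha)$. The result follows from Theorem \ref{thm:conc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $j\geq1$ be an integer, and apply Theorem \ref{thm:general} with $\e/4$ in place of $\e$. It shows that every probability measure on $\Spec_{e^{-j}}(A)$ gives mass $\Omega_\e(e^{-(2+\e/4)j})$ to some subspace of dimension $O_\e(\log(2/\alpha))$. By the minimax theorem, there is a random subspace $N_j$ obeying the same bound on its dimension which contains each $\gamma\in\Spec_{e^{-j}}(A)$ with probability $\Omega_\e(e^{-(2+\e/4)j})$.

Choose $j\geq1$ at random with probability proportional to $e^{-\e j/4}$, and put $N:=N_j$. Then for every $\gamma$,
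\[\P(\gamma\in N)\gg_\e|\widehat{\mu_A}(\gamma)|^{2+\e/2}.\]
Hence there is $\eta_0=\eta_0(\e)>0$ such that $\P(\gamma\in N)\geq|\widehat{\mu_A}(\gamma)|^{2+\e}$ whenever $|\widehat{\mu_A}(\gamma)|<\eta_0$. The span $N'$ of $\Spec_{\eta_0}(A)$ has dimension $O_\e(\log(2/\alpha))$ by Theorem \ref{thm:chang}(i). We take $V$ to be the annihilator of $N+N'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bog}]
Let $V$ be the random subspace of Theorem \ref{thm:main}. For (i), take $\e=1$ and write $\phi=\sum_\gamma w_\gamma\gamma$ with $w_\gamma\geq0$. The mean of $\E_{v\in V}\phi(v)$ over $V$ is
\[\sum_\gamma w_\gamma\P(\gamma\in V^\perp)\geq\sum_\gamma w_\gamma|\widehat{\mu_A}(\gamma)|^3\geq\E_{a,b,c\in A}\phi(a+b+c).\]
For (ii), normalise so that $\|f\|_2=1$. The mean of $\|f*\mu_V\|_2^2$ is at least $\sum_\gamma|\widehat f(\gamma)|^2|\widehat{\mu_A}(\gamma)|^{2+\e}$, which by Jensen's inequality is at least $\eta^{1+\e/2}$. In each case some $V$ does at least as well as the mean.
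\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:energy}]
By duality we may regard $A$ and $B$ as subsets of $\widehat G$. Note that $K\geq1$, and that $|B|\leq K|A|$ because $E(A,B)\leq|A|^2|B|$. If $|A|\leq K^\e$, then a single element of $B$ suffices. So we may assume that $\log K\leq\e^{-1}\log|A|$.

Let $\rho$ and $\sigma$ be the uniform measures on $A$ and $B$, and put $\nu:=|A||\widehat\rho|^2$. Then $0\leq\nu\leq|A|$, $\E_x\nu(x)=1$, and
\[\E_x\nu(x)|\widehat\sigma(x)|^2=\frac{E(A,B)}{|A||B|^2}\geq\frac1K.\]
It follows that $|\widehat\sigma|^2\geq1/(2K)$ on a set of density at least $1/(2K|A|)$. Thus $\sigma$ is $(h,s)$-biased with $s:=1+\frac12\log K$ and $h:=1+\log(K|A|)\ll_\e\log(2|A|)$. Theorem \ref{thm:conc} completes the proof.
\end{proof}

We do not know whether Theorem \ref{thm:main} holds with $\e=0$, or whether the logarithmic factor in Theorem \ref{thm:general} can be removed in every finite abelian group.

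\begin{thebibliography}{99}

\bibitem{BK} M. Bateman and N. H. Katz, \emph{New bounds on cap sets}, J. Amer. Math. Soc. \textbf{25} (2012), 585--613.

\bibitem{Bloom} T. F. Bloom, \emph{A quantitative improvement for Roth's theorem on arithmetic progressions}, J. Lond. Math. Soc. \textbf{93} (2016), 643--663.

\bibitem{Chang} M.-C. Chang, \emph{A polynomial bound in Freiman's theorem}, Duke Math. J. \textbf{113} (2002), 399--419.

\bibitem{Cohen} A. Cohen, preprint on subsets of $\F_2^n$ of moderate doubling (cited from memory).

\bibitem{Conant} G. Conant, \emph{Quantitative structure of stable sets in arbitrary finite groups}, arXiv:2004.02819.

\bibitem{CS} E. Croot and O. Sisask, \emph{A probabilistic technique for finding almost-periods of convolutions}, Geom. Funct. Anal. \textbf{20} (2010), 1367--1396.

\bibitem{Fei} Y. Fei, \emph{Improved almost-periodicity bounds and the Bogolyubov--Ruzsa lemma}, arXiv:2611.38354.

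\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{On a conjecture of Marton}, Ann. of Math. \textbf{201} (2025), 515--549.

\bibitem{Green} B. Green, \emph{A Szemer\'edi-type regularity lemma in abelian groups, with applications}, Geom. Funct. Anal. \textbf{15} (2005), 340--376.

\bibitem{HKL} K. Hosseini, Z. Kelley and S. Lovett, \emph{Improvements and barriers on the Bogolyubov--Ruzsa theorem}, arXiv:2612.03344.

\bibitem{KM} Z. Kelley and R. Meka, \emph{Strong bounds for 3-progressions}, Proc. 64th FOCS (2023), 933--973.

\bibitem{Mon} A. Montanari, \emph{Estimating random variables from random sparse observations}, European Trans. Telecommun. \textbf{19} (2008), 385--403.

\bibitem{PRS} J. Polcyn, C. Reiher and T. Schoen, \emph{The last Schoen theorem}, arXiv:2612.02101.

\bibitem{RT} P. Raghavendra and N. Tan, \emph{Approximating CSPs with global cardinality constraints using SDP hierarchies}, Proc. 23rd SODA (2012), 373--387.

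\bibitem{Sanders} T. Sanders, \emph{On the Bogolyubov--Ruzsa lemma}, Anal. PDE \textbf{5} (2012), 627--655.

\bibitem{SY} I. D. Shkredov and S. Yekhanin, J. Combin. Theory Ser. A \textbf{118} (2011), 1086--1093.

\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.

\bibitem{TW} C. Terry and J. Wolf, \emph{Quantitative structure of stable sets in finite abelian groups}, Trans. Amer. Math. Soc. \textbf{373} (2020), 3885--3903.

\end{thebibliography}

\end{document}
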